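\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Hilbert compression of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\Out(F_n)$ and $\Aut(F_n)$ have Hilbert compression
exponent one. More precisely, for every $p\geq 1$ these groups admit
Lipschitz maps into $L^p$ which shrink large distances by at most a
polylogarithmic factor. The main tool is a linear estimate for
distances in the spine of Outer space.
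\end{abstract}

\maketitle

\section{Introduction}

The \emph{$L^p$-compression exponent} of a finitely generated group
with a word metric $d$ is the supremum of all $\alpha\geq 0$ for which
the group admits a Lipschitz map $f$ into an $L^p$-space with
$\Vert f(g)-f(h)\Vert\geq d(g,h)^\alpha$ whenever $d(g,h)$ is large.
For $p=2$ this is the \emph{Hilbert compression exponent} of Guentner
and Kaminker \cite{GK04}, who proved that a value greater than $1/2$
implies exactness.

The Hilbert compression exponent equals one for hyperbolic groups
\cite{BS08}, for cocompactly cubulated groups \cite{CN05}, for lattices
in semisimple Lie groups \cite{T11} and for mapping class groups
\cite{Hu17}. Bestvina, Guirardel and Horbez \cite{BGH22} showed that
the outer automorphism group $\Out(F_n)$ of a free group is exact, and
hence embeds coarsely into Hilbert space. Their argument gives no
estimate, and exactness alone does not force the exponent to be positive
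\cite{Au11}. To our knowledge, no positive lower bound was known for any
$n\geq 3$. The proof for mapping class groups rests, through
\cite{BBF15}, on the Masur--Minsky distance formula. In $\Out(F_n)$, by
contrast, the Dehn function is exponential (see \cite{HM13a}) and
folding paths need not be quasi-geodesics \cite{QR18}.

The purpose of this article is to determine the exponent. We prove

\begin{theo}\label{main}
Let $n\geq 2$ and let $d$ be a word metric on $\Out(F_n)$ or on
$\Aut(F_n)$. There is a number $c>0$ such that for every
$p\in[1,\infty)$ the group admits a $1$-Lipschitz map $f$ into an
$L^p$-space with
\[\Vert f(g)-f(h)\Vert\geq \frac{d(g,h)}{(\log d(g,h))^c}
\quad\text{whenever } d(g,h)\geq c.\]
In particular, the $L^p$-compression exponent of these groups equals one.
\end{theo}

For $p=2$ some loss is unavoidable, because the groups contain
quasi-isometrically embedded trivalent trees \cite{Bo86}. The maps are
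built from random partitions of the following kind.

\begin{defi}
An \emph{$(R,\eps,\Lambda)$-partition} of a finite metric space $Y$ is a
random partition of $Y$ into sets of diameter at most $\Lambda$ such that
each ball of radius $R$ in $Y$ is contained in a single part with
probability at least $1-\eps$.
\end{defi}

\begin{theo}\label{partitions}
For each of the groups in Theorem \ref{main} there is a number $c>0$
such that for all $R\geq 4$, every finite subset has an
$(R,\frac12,R(\log R)^c)$-partition.
\end{theo}

The proof is by induction on $n$. As in \cite{BGH22}, the induction
passes to stabilizers of simpler objects, which for us are free
splittings. We unfold all trees in a large ball of the spine of Outer
space towards a base point, in such a way that adjacent trees remain
adjacent. This is a relative of Hatcher's surgery flow \cite{Ha95} and of
the combing rectangles of Handel and Mosher \cite{HM13b}. Once a tree
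has moved by a fixed multiple of $R$, some edge of the unfolded tree is
shared by the unfoldings of all trees within distance $R$. The
\emph{linear} dependence on $R$ comes from Proposition \ref{linear},
which is the main new ingredient.

The argument does not use the exactness of $\Out(F_n)$ and so gives a
new proof of it. It does not decide whether the Assouad--Nagata dimension
of $\Out(F_n)$ is finite.

\section{Random partitions}\label{random}

This section contains the general facts about partitions which we need.
All metrics on groups and graphs are integer valued, balls are closed,
and $\log$ is the logarithm to base two.

We first allow the size of the parts to depend on the diameter of the
set to be partitioned. Call a metric space $X$ \emph{padded}, with
exponent $c$, if the following holds. Let $D\geq 2$, $R\geq 1$,
$0<\eps\leq 1/2$ and write
\[u=\eps^{-1}\log D.\]
Then every finite set $Y\subset X$ of diameter at most $D$ has an
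$(R,\eps,Ru^c)$-partition.

Since $u\geq 2$, multiplicative constants can be absorbed into the
exponent. If $Ru^c\geq D$ then the trivial partition will do. Pulling
back partitions shows that a space which embeds quasi-isometrically into
a padded space is padded. A product of two padded spaces is padded, and
so is $\mathbb{Z}$, as one sees by cutting it into intervals of equal
length with a random offset.

The second part of the next lemma is the partition scheme of \cite{CKR05}.

\begin{lemma}\label{criterion}
Let $\cZ$ be a family of subsets of $X$ which are padded with a common
exponent. Each of the following conditions implies that $X$ is padded.
\begin{enumerate}
\item There is a number $c$ such that for $Y,D,R,\eps$ as above with
$Ru^c\leq D$, there is a random partition of $Y$ which cuts each
$R$-ball with probability at most $\eps$, and each of whose parts lies in
the $Ru^c$-neighborhood of a member of $\cZ$.
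\item There is a number $C\geq 1$ such that for every finite set
$Y\subset X$ of diameter at most $D$ and every $R\in[1,D]$, there is a map
$\lambda:Y\to\cZ$ with $d(y,\lambda(y))\leq CR$ which takes at most $CD$
values on each $R$-ball in $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume (1) and put $M=Ru^c\leq D$. Map each part into a member of $\cZ$,
moving points by at most $M$. The image has diameter at most $3D$.
Subdivide the part by pulling back an $(R+2M,\eps,\Lambda)$-partition of
the image, where $\Lambda=(R+2M)(\eps^{-1}\log 3D)^{c'}$ and $c'$ is the
common exponent. The result is an $(R,2\eps,\Lambda+2M)$-partition of
$Y$. Replacing $\eps$ by $\eps/2$ shows that $X$ is padded.

We deduce (1) from (2). Let $k=\lceil\eps^{-1}\ln(CD)\rceil$. There is
a number $c$, depending only on $C$, with $2k(C+1)\leq u^c$. If
$Ru^c\leq D$, we can take a map $\lambda$ for the scale $2kR$. Choose
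$j\in\{0,\dots,k-1\}$ and a linear order on $\lambda(Y)$, independently
and uniformly at random. Let $\lambda'(y)$ be the first element of
$\lambda(B(y,(2j+1)R))$, and partition $Y$ into the fibers of
$\lambda'$. We have $d(y,\lambda'(y))\leq 2kR(C+1)\leq Ru^c$.

Fix $y$ and let $n_i$ be the cardinality of $\lambda(B(y,2iR))$. If the
first element of $\lambda(B(y,(2j+2)R))$ belongs to $\lambda(B(y,2jR))$,
then $\lambda'$ is constant on $B(y,R)$. So this ball is cut with
probability at most
\[\frac1k\sum_{j=0}^{k-1}\Bigl(1-\frac{n_j}{n_{j+1}}\Bigr)\leq
\frac1k\ln\frac{n_k}{n_0}\leq\eps.\qedhere\]
\end{proof}

To verify condition (2) we move the points of $Y$ along paths with a
common time parameter. The following lemma chooses a time to stop. In the
applications, $\rho_y(t)$ is the distance from $y$ to its position at
time $t$.

\begin{lemma}\label{times}
Let $K,R,N\geq 1$ and $M\geq K$. For each point $y$ of a metric space
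$Y$ let $\rho_y:\{0,\dots,N\}\to[0,\infty)$ be a function, and assume that
\[|\rho_y(t)-\rho_z(t)|\leq Kd(y,z),\quad
|\rho_y(t+1)-\rho_y(t)|\leq K,\quad \rho_y(N)\leq K.\]
Put $Y^*=\{y\mid\rho_y(0)>M+2KR\}$. Then there is a map
$t:Y^*\to\{0,\dots,N\}$ with the following properties.
\begin{enumerate}
\item $\rho_y(t(y))\leq M+3KR$.
\item $\rho_y(t')>M$ for some $t'\geq t(y)$.
\item For every $y\in Y$, the map $t$ takes at most $2\log N+3$ values
on $Y^*\cap B(y,R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau_y(r)$ be the largest time $t$ with $\rho_y(t)>r$. For
$y\in Y^*$ let $t(y)$ be the integer in the interval
\[I(y)=[\tau_y(M+2KR),\tau_y(M)]\]
which is divisible by the highest power of two. If $0\in I(y)$ this means
$t(y)=0$. The first two properties are immediate.

Let $y\in Y$ and $z\in Y^*\cap B(y,R)$. Then $s=\tau_y(M+KR)$ is defined,
and $s\in I(z)$. Suppose that $t(z)$ is an odd multiple of $2^v$. Then
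$t(z)\pm2^v\notin I(z)$, so $t(z)$ is the multiple of $2^v$ nearest to
$s$ from above or from below. As $0\leq v\leq\log N$, this proves (3).
\end{proof}

Now we remove the dependence on $D$. The passage from partitions to
embeddings is a standard argument which goes back to \cite{R99}.

\begin{proposition}\label{embedding}
Every padded space satisfies the conclusions of Theorems \ref{main} and
\ref{partitions}.
\end{proposition}
\begin{proof}
Let $c$ be the exponent and choose $D_0\geq 2$ such that
$(8\log^2D)^c\leq D^{1/4}$ for all $D\geq D_0$. Let $R\geq4$ and
$D_*=\max(D_0,R^4)$. A finite set of diameter at most $D$, where
$D\geq D_*$, has an $(R,1/(8\log D),D^{1/2})$-partition. Apply this again
to each part, with $D^{1/2}$ in place of $D$, and continue until the
bound on the diameters is smaller than $D_*$. The error probabilities
double at each step and are at most $1/8$, so their sum is at most $1/4$.
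A last step with $\eps=1/4$ and $D=D_*$ yields an
$(R,\frac12,R(\log R)^{c'})$-partition, with $c'$ depending only on $c$.

Let $Y$ be finite. For $i\geq2$ take such a partition for $R=2^i$, and
give its parts independent random signs. If $y$ lies in the part $P$, let
$f_i(y)$ be the sign of $P$ multiplied by $\min(2^i,d(y,Y-P))$. This is a
random variable, and $|f_i(y)-f_i(z)|\leq 2d(y,z)$. If
$d(y,z)>2^ii^{c'}$ then $y,z$ lie in different parts. In this case, with
probability at least $1/4$ the signs differ and $|f_i(y)|=2^i$. Hence
$\Vert f_i(y)-f_i(z)\Vert_p\geq2^{i-2}$.

Fix $y_0\in Y$. The map
\[f(y)=\Bigl(\frac{f_i(y)-f_i(y_0)}{2i^2}\Bigr)_{i\geq2}\]
into the $\ell^p$-sum of these $L^p$-spaces is $1$-Lipschitz. The largest
$i$ with $2^ii^{c'}<d(y,z)$ gives the lower bound in Theorem \ref{main},
with a constant independent of $Y$ and $p$. Finally, take an ultralimit
over the finite subsets containing $y_0$, and recall that an ultraproduct
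of $L^p$-spaces is an $L^p$-space \cite{DK72}.
\end{proof}

\section{Extensions with free kernel}\label{extensions}

In this section $E$ is a finitely generated group, and $F$ is a normal
subgroup which is free of finite rank at least two. Let $d$ be the word
metric on $E$ for a finite symmetric generating set containing a basis of
$F$. We write $d_F$ for the distance and $[g,h]$ for the segments in the
Cayley tree of this basis.

The subgroup $F$ may be distorted. Nevertheless, $d$ respects the order
along segments. The proof uses the sections of \cite{Mo96} and the ladders
of \cite{Mi98}.

\begin{lemma}\label{between}
There is a number $A\geq1$ such that $d(g,k)\leq Ad(g,h)$ for all
$g,h\in F$ and all vertices $k\in[g,h]$.
\end{lemma}
\begin{proof}
We may assume that $g=1$ and $k\neq1,h$. The group $E$ acts on $\partial F$
by conjugation, and on $F<E$ this action agrees with left translation.
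Choose $\xi_1,\xi_2,\xi_3\in\partial F$ such that the line from $\xi_1$ to
$\xi_2$ passes through $1,k,h$ in this order, and such that the projection
of $\xi_3$ to this line is $k$. For $e\in E$ let $L(e)$ be the oriented
line from $e^{-1}\xi_1$ to $e^{-1}\xi_2$. Let $a(e)$ and $b(e)$ be the
projections of $1$ and of $e^{-1}\xi_3$ to $L(e)$.

Conjugation by a generator $s$ is a quasi-isometry of the Cayley tree
which fixes $1$ and maps $(es)^{-1}\xi_i$ to $e^{-1}\xi_i$. Quasi-isometries
of trees coarsely preserve medians and the order along lines. So there is
a number $B$, independent of all choices, such that
\[d_F(s\,a(es)s^{-1},a(e))\leq B,\quad d_F(s\,b(es)s^{-1},b(e))\leq B,\]
and such that for $d_F(a(e),b(e))>B$ the order of $a(es),b(es)$ on $L(es)$
agrees with the order of $a(e),b(e)$ on $L(e)$. In particular, the maps
$e\mapsto ea(e)$ and $e\mapsto eb(e)$ are $(B+1)$-Lipschitz for $d$.

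We have $a(1)=1$, $b(1)=k$ and $a(h)=1$, $b(h)=h^{-1}k$, so the orders for
$e=1$ and $e=h$ are opposite. Hence a geodesic in $E$ from $1$ to $h$
contains a point $e$ with $d_F(a(e),b(e))\leq B$. Then
\[d(1,k)\leq d(1,ea(e))+B+d(eb(e),k)\leq2(B+1)d(1,h)+B.\qedhere\]
\end{proof}

\begin{proposition}\label{extension}
If $E/F$ is padded then $E$ is padded.
\end{proposition}
\begin{proof}
We first show that $(F,d)$ is padded, using part (2) of Lemma
\ref{criterion} for the family of singletons. Let $Y\subset F$ be finite
of diameter at most $D$. After a translation we have $1\in Y$.
Conjugation by $y\in Y$ is a product of at most $D$ automorphisms from a
fixed finite set, and it maps some basis element to a reduced word of
length $2d_F(1,y)+1$. Therefore $d_F(1,y)\leq N$ for an integer
$N\leq2^{CD}$, where $C$ does not depend on $Y$.

Let $y_t$ be the prefix of $y$ of length $\min(t,d_F(1,y))$ and put
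$\rho_y(t)=d(y,y_t)$. If $t$ is at most the length of the common prefix of
$y$ and $z$ then $y_t=z_t$. Otherwise $y_t,z_t\in[y,z]$, and
$\rho_y(t),\rho_z(t)\leq Ad(y,z)$ by Lemma \ref{between}. Thus Lemma
\ref{times} applies with $K=A$ and $M=AR$.

Put $\lambda(y)=y_{t(y)}$ for $y\in Y^*$ and $\lambda(y)=1$ otherwise. Then
$d(y,\lambda(y))\leq4AR$. Let $y\in Y$ and $z\in Y^*\cap B(y,R)$. By part
(2) of Lemma \ref{times}, $t(z)$ is at most the length of the common prefix
of $y$ and $z$, so $\lambda(z)=y_{t(z)}$. Hence $\lambda$ takes at most
$2\log N+4$ values on $B(y,R)$, as required.

The cosets of $F$ in $E$ are all isometric to $(F,d)$. The projection
$E\to E/F$ is $1$-Lipschitz for the quotient word metric, and the preimage
of a set of diameter $\Lambda$ lies in the $\Lambda$-neighborhood of a
coset. Pulling back partitions from $E/F$ therefore verifies part (1) of
Lemma \ref{criterion}.
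\end{proof}

\section{A linear distance estimate}\label{estimate}

The goal of this section is to bound the distance between two trees in
terms of data attached to single edges. From now on $F=F_n$ with
$n\geq2$, and constants may depend on $n$.

A \emph{collapse} of a simplicial tree with a group action contracts each
component of an invariant subforest to a point. The \emph{core} of a free
cocompact action of a nontrivial group is the minimal invariant subtree;
we use the same term for any free action of a nontrivial finitely generated
group. Let $\cK$ be the graph whose vertices are the minimal free simplicial
$F$-trees without vertices of valence two, up to equivariant isomorphism.
Two trees are adjacent if one collapses to the other. This is the
one-skeleton of the spine of Outer space. It is connected and locally
finite, and $\Out(F)$ acts on it properly and cocompactly \cite{CV86}. A
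tree in $\cK$ has at most $3n-3$ orbits of edges.

For an induction we need a version with marked points. Let $G$ be a free
group of finite rank $b\geq0$, and let $\cM$ be a nonempty free $G$-set
with $m<\infty$ orbits. A \emph{marked tree} is a simplicial tree $\Theta$
with a free $G$-action and an equivariant map from $\cM$ to its vertices.
The image points are the \emph{marks}, and the smallest subtree containing
them is the \emph{hull}. The \emph{natural vertices} are the marks and the
branch points of the hull. They divide the hull into \emph{natural edges},
of which there are at most $3b+2m$ orbits.

Write $[\Theta]$ for the class of the hull up to equivariant homeomorphism
respecting the marks. These classes are the vertices of a graph
$\cK(G,\cM)$, in which two classes are adjacent if they have
representatives related by a collapse. For $G=F$, passing to the core and
erasing vertices of valence two defines a $1$-Lipschitz map
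$\cK(F,\cM)\to\cK$.

A \emph{morphism} of marked trees is an equivariant simplicial map which
sends edges to edges and respects the marks. Suppose that it identifies two
edges with a common initial vertex. As the action on the target is free,
these edges lie in different orbits, and so do their terminal vertices.
Identifying them equivariantly is an \emph{elementary fold}. A morphism
whose source has $q$ orbits of edges is a composition of at most $q$
elementary folds and an embedding \cite{St83}.

\begin{lemma}\label{bounded}
Let $\Theta,\Theta'$ be marked trees.
\begin{enumerate}
\item If they differ by an elementary fold then
$d([\Theta],[\Theta'])\leq2$.
\item Suppose that $\Theta$ has at most $q$ orbits of edges, and that some
equivariant map of vertex sets $\Theta\to\Theta'$ respects the marks and
sends adjacent vertices to vertices of distance at most $a$. Then
$d([\Theta],[\Theta'])\leq2qa+1$.
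\item If there is a morphism $\Theta\to\Theta'$ for which each edge has at
most $k$ preimages, then $d([\Theta],[\Theta'])\leq C(b,m)k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The tree obtained by folding only the initial halves of the two edges
collapses to both $\Theta$ and $\Theta'$. This shows (1). For (2), collapse
the edges whose endpoints have the same image, and subdivide the others so
as to obtain a morphism. It factors into at most $qa$ elementary folds and
an embedding.

For (3), project $\Theta'$ to its hull and collapse all but one edge in
each natural edge. This does not change the class and leaves at most
$3b+2m$ orbits of edges. The image of a natural edge of $\Theta$ crosses
each of these orbits at most $k$ times. Now apply (2) to the hull of
$\Theta$ with its natural edges.
\end{proof}

Let $T_0,\dots,T_\ell$ be a path in $\cK$, where we allow consecutive trees
to be equal. A \emph{track} along this path is a sequence of vertices
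$x_j\in T_j$ such that the collapse between $T_j$ and $T_{j+1}$, in
whichever direction it goes, sends one of $x_j,x_{j+1}$ to the other. Every
vertex of $T_0$ is the start of a track, and $F$ acts on the set of tracks.

\begin{defi}
A segment $[x,y]$ between vertices of $T\in\cK$ is \emph{$\ell$-collapsible}
if there is a path $T=T_0,\dots,T_\ell$ in $\cK$ with tracks starting at
$x$ and at $y$ which end at the same vertex.
\end{defi}

We use three elementary observations.
\begin{itemize}
\item[(C1)] Every subsegment of a translate of $[x,y]$ is collapsible along
the same path. Indeed, a collapse maps segments onto segments, so the tracks
can be chosen between the translates of the given ones.
\item[(C2)] A $1$-collapsible segment has length at most $3n-3$.
\item[(C3)] Let $G<F$ and let $T\in\cK$ be marked by $\cM$. If one orbit of
marks is moved across an $\ell$-collapsible segment, then $[T]$ moves by at
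most $2\ell$ in $\cK(G,\cM)$. Indeed, follow all marks equivariantly along
tracks, using the same tracks in both markings for the other orbits. This
gives two paths of length $\ell$ with a common endpoint.
\end{itemize}

Let $G<F$ and $T\in\cK$. An \emph{$(\ell,q)$-system} over $T$ is a marked
$G$-tree $\Theta$, with $m\leq q$ and at most $q$ orbits of edges, together
with a $G$-equivariant map $\varphi$ from its vertices to the vertices of
$T$. We require that $[\varphi(v),\varphi(w)]$ is $\ell$-collapsible for
every edge $[v,w]$. Different edges may use different paths in $\cK$. The
map $\varphi$ makes $T$ a marked $G$-tree, and the \emph{cost} of the system
is $d([\Theta],[T])$.

Suppose that $\varphi$ separates the endpoints of each edge. After
subdividing $\Theta$ it then extends to a morphism $\Theta\to T$. We call
the original edges \emph{strands}; each of them embeds in $T$. A
\emph{partial folding} is a marked tree $\Delta$ with a factorization
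$\Theta\to\Delta\to T$ into morphisms, the first of which is surjective.

\begin{lemma}\label{partial}
A partial folding of an $(\ell,q)$-system has a coarser cell structure for
which it is an $(\ell,5q)$-system.
\end{lemma}
\begin{proof}
Take as vertices the branch points of $\Delta$ and the images of the
endpoints of the strands. Since strands embed in $\Delta$, this includes all
leaves, and each of the resulting edges is contained in the image of a
strand. By (C1), its image in $T$ is $\ell$-collapsible. The graph
$\Delta/G$ has rank at most $q$ and at most $q+1$ leaves. So it has at most
$4q$ vertices and at most $5q$ edges.
\end{proof}

The length of an $\ell$-collapsible segment can be exponential in $\ell$.
Thus Lemma \ref{bounded} gives only an exponential bound for the cost, and
we need much more.

\begin{proposition}\label{linear}
For every $q$ there is a number $C(q)$ such that for all $\ell\geq1$, the
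cost of an $(\ell,q)$-system is at most $C(q)\ell$.
\end{proposition}
\begin{proof}
We use induction on the rank $b\leq q$ of $G$, for all $q$ simultaneously.
If $b=0$ then every hull collapses to a point and the cost is at most two.
Let $b\geq1$ and let $\Theta$ be an $(\ell,q)$-system over $T$. Below, $C$
denotes constants depending only on $b,q,n$. Collapsing the edges whose
endpoints have the same image changes the cost by at most one, so we may
assume that there are no such edges.

\smallskip\noindent
\emph{Step 1. Let $e$ be an edge in the core of a partial folding $\Delta$.
Then $\Delta$ can be folded further to a partial folding $\Delta'$ with
$d([\Delta],[\Delta'])\leq C\ell$, in which each component of the complement
of the open edges $ge$ $(g\in G)$ embeds in $T$.}

Remove these open edges from $\Delta$. The components form one or two
orbits. Since $e$ is in the core, the stabilizer $G_v$ of a component
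$\Delta_v$ has rank less than $b$. Mark $\Delta_v$ by the marks of $\Delta$
which it contains and by the ends of the removed edges attached to it. By
Lemma \ref{partial} and (C1), it is an $(\ell,5q+2)$-system for $G_v$. The
induction hypothesis shows that its class has distance at most $C\ell$ from
the class of its image in $T$.

Any $G_v$-tree with the same set of marks can be glued equivariantly in
place of $\Delta_v$ and its translates. The hull of the result is the union
of the hulls of the pieces and the translates of $e$. So its class depends
only on the classes of the pieces, and a collapse of a piece extends to a
collapse of the whole tree. Replacing each component by its image in $T$
gives $\Delta'$.

\smallskip\noindent
\emph{Step 2. There is a partial folding $\Delta$ with
$d([\Theta],[\Delta])\leq C\ell$ which either embeds in $T$, or whose core is
covered by the translates of the image of a single strand.}

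Let $s_1,\dots,s_r$, $r\leq q$, represent the orbits of strands. For a
partial folding $\Delta$, let $H_i$ be the image of $s_i$ in the finite
graph $\Delta/G$. These connected subgraphs cover $\Delta/G$, and their Euler
characteristics satisfy $1-b\leq\chi(H_i)\leq1$. Call $H_i$ \emph{immersed}
if its map to $T/G$ is locally injective.

An elementary fold identifies one pair of edges and one pair of vertices of
$\Delta/G$. If $H_i$ contains both edges, then it is not immersed and
$\chi(H_i)$ does not change. If it contains both vertices but not both
edges, then $\chi(H_i)$ drops by one. In all other cases $H_i$ is mapped
injectively. Thus $\chi=\sum_i\chi(H_i)$ never increases under folding.
Moreover, as long as $\chi$ is constant, an immersed $H_i$ is mapped
injectively and remains immersed.

Starting from $\Theta$, we repeat the following procedure, and we stop as
soon as one of the two desired conclusions holds. For $i=1,\dots,r$ in turn,
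apply Step 1 to an edge of the core whose projection is not contained in
$H_i$. This makes $H_i$ immersed. If $\chi$ has not dropped during these $r$
operations, then all the $H_i$ are now immersed. In that case continue with
elementary folds until $\chi$ drops or we stop. Before the last of these
folds each $H_i$ is mapped injectively, so each edge has at most $r$
preimages. By Lemma \ref{bounded}, these folds together move the class by at
most $C$.

Each round moves the class by at most $C\ell$, and each round but the last
decreases $\chi$. So there are at most $qb+1$ rounds, which proves the claim.

\smallskip\noindent
\emph{Step 3. Halving $\ell$.}

Let $\Delta$ be as in Step 2. If it embeds in $T$ then $[\Delta]=[T]$ and we
are done. Otherwise collapse $\Delta$ to its core $\Delta_0$. This moves each
mark to its nearest point in the core. Restricting $\Delta\to T$ to the core
defines a new marking of $T$. A mark is joined to the core by at most $5q$
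edges of the cell structure in Lemma \ref{partial}. Hence by (C3), the two
markings of $T$ have distance at most $C\ell$.

The tree $\Delta_0$ is covered by the translates of an arc $s$, the
intersection of the core with the image of one strand. Subdivide the natural
edges of $\Delta_0$ at the translates of the endpoints of $s$. This gives at
most $3b+2m+2$ orbits of edges, each contained in a translate of $s$. By
(C1), their images are all collapsible along \emph{the same} path
$T=T_0,\dots,T_\ell$.

Subdivide each edge $[v,w]$ once more, into $[v,v']$, $[v',w']$ and $[w',w]$.
We assign tracks along the path to all vertices, $G$-equivariantly. To $v$
and $w$ we assign arbitrary tracks starting at their images in $T$. To $v'$
and $w'$ we assign tracks which also start at the images of $v$ and $w$,
respectively, and which meet in $T_\ell$. Put $k=\lfloor\ell/2\rfloor$ and
map each vertex to the position of its track in $T_k$. The middle edges are
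then collapsible along $T_k,\dots,T_\ell$, and the outer edges are
collapsible along $T_k,\dots,T_0$. We obtain a
$(\lceil\ell/2\rceil,q_0)$-system over $T_k$, where
\[q_0=3(3b+2m+2).\]
Its underlying class is $[\Delta_0]$, and the marked tree $T_k$ has distance
at most $k$ from the marked tree $T$.

Let $\kappa(\ell,q)$ be the supremum of the costs of the $(\ell,q)$-systems
with the given values of $b$ and $m$. We have shown that
\[\kappa(\ell,q)\leq C\ell+\kappa(\lceil\ell/2\rceil,q_0).\]
The number $q_0$ depends only on $b$ and $m$. By (C2) and Lemma
\ref{bounded}, $\kappa(1,q)$ is finite for every $q$. Iterating the
inequality and summing a geometric series completes the proof.
\end{proof}

\section{Unfolding the spine}\label{spine}

We now construct the labelings required in Lemma \ref{criterion} for the
graph $\cK$, and we deduce the theorems from the introduction.

Let $o\in\cK$ be the Cayley tree of a basis $S$ of $F$. Fix three points of
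$\partial F$ whose median in $o$ is the identity. For $T\in\cK$ let $x_T$ be
their median in $T$. Collapses respect these base points. We mark $T$ by
$\cM=F$, using the map $g\mapsto gx_T$. The construction in the next lemma
resembles the approximations of trees in \cite{GL95}.

\begin{lemma}\label{flow}
There is a number $C$ with the following property. Let $\cB\subset\cK$ be the
ball of radius $D\geq1$ about $o$. Then there is an integer
$1\leq N\leq2^{CD}$, and for each $T\in\cB$ there are morphisms of marked trees
\[\Gamma_0(T)\to\Gamma_1(T)\to\dots\to\Gamma_N(T)\to T\]
such that the following holds.
\begin{enumerate}
\item $\Gamma_t(T)$ equals its hull, and its natural edges embed in $T$.
\item A collapse $T\to T'$ of trees in $\cB$ lifts to a collapse
$\Gamma_t(T)\to\Gamma_t(T')$ respecting the marks.
\item Let $\Phi_t(T)\in\cK$ be the vertex defined by the core of
$\Gamma_t(T)$. Then
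\[d(\Phi_0(T),o)\leq C,\quad d(\Phi_t(T),\Phi_{t+1}(T))\leq2,\quad
d(\Phi_N(T),T)\leq C.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The set $W_T=\{w\in F\mid d_T(x_T,wx_T)\leq4n\}$ generates $F$ and has
uniformly bounded cardinality. Let $\Omega\subset F$ be the set of all
suffixes of the reduced $S$-words which represent elements of $W_T$ for some
$T\in\cB$. For an edge $e$ of $T$ put
\[H(e)=\{g\in F\mid e\text{ separates }x_T\text{ from }gx_T\}.\]
Distinct edges of $T$ give distinct sets, and $H(e)$ does not change under a
collapse in which $e$ survives. Let $\mathcal H$ be the family of all sets
$H(e)$ which meet $\Omega$, where $e$ is an edge of a tree in $\cB$.

A collapse changes $d_T(x_T,gx_T)$ by at most a uniform factor. So for
$T\in\cB$ this distance agrees with the $S$-length of $g$ up to a factor
exponential in $D$. The cardinality of $\cB$ is at most exponential in $D$ as
well. It follows that the same is true of the lengths of the elements of
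$\Omega$, of the cardinality of $\Omega$, and of $N=|S\times\mathcal H|$.

Enumerate $S\times\mathcal H$ so that $(s,H)$ precedes $(s,H')$ whenever
$H\supsetneq H'$. Let $A^t_s(T)$ be the union of $x_T$ and the edges $e$ of
$T$ for which $(s,H(e))$ is among the first $t$ pairs. If $e'$ lies between
$x_T$ and $e$ then $H(e')\supsetneq H(e)$. Hence $A_s^t(T)$ is a subtree.

Let $\Psi_t(T)$ be the quotient of $F\times T$ by the identifications
\[(g,x)\sim(gs,s^{-1}x)\qquad(g\in F,\ s\in S,\ x\in A^t_s(T)).\]
It consists of copies of $T$, glued along nonempty subtrees in the pattern of
the Cayley tree, so it is a tree. The group $F$ acts on the first coordinate.
With the marks $(g,x_T)$, the map $(g,x)\mapsto gx$ is a morphism to $T$.
Define $\Gamma_t(T)$ to be the hull of $\Psi_t(T)$.

This hull is the union of the translates of the arcs from
$(1,x_T)=(s,s^{-1}x_T)$ to $(s,x_T)$, where $s\in S$. Each such arc lies in
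one copy of $T$ and therefore embeds in $T$. Every natural edge is contained
in one of these translates, which proves (1). The quotient maps
$\Psi_t(T)\to\Psi_{t+1}(T)$ restrict to morphisms of the hulls.

A collapse $T\to T'$ maps $A^t_s(T)$ onto $A^t_s(T')$. Surviving edges are
subject to the same identifications for $T$ as for $T'$. So the induced map
$\Psi_t(T)\to\Psi_t(T')$ is bijective on the edges which it does not
contract, and hence it is a collapse. Restricting to the hulls gives (2).

For $t=0$ the copies of $T$ are glued along single points. The above arcs
define a morphism from a subdivision of $o$ to $\Gamma_0(T)$ for which each
edge has at most $n$ preimages. Passing from $t$ to $t+1$ adds at most one
edge to one of the trees $A^t_s(T)$, so it changes $\Psi_t(T)$ by at most one
elementary fold. Lemma \ref{bounded} now gives the first two estimates in (3).

Finally, $A^N_s(T)$ contains $\Omega x_T$ for all $s$. Let $w\in W_T$ have
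prefixes $1=g_0,\dots,g_k=w$. Since $g_i^{-1}w$ is a suffix of $w$, the points
$(g_i,g_i^{-1}wx_T)$ are all identified in $\Psi_N(T)$. Thus the mark
$(w,x_T)=(1,wx_T)$ has distance at most $4n$ from $(1,x_T)$. As $W_T$
generates $F$, the tree $\Gamma_N(T)$ has a uniformly bounded number of orbits
of edges. Lemma \ref{bounded} gives the last estimate.
\end{proof}

An edge $e$ in the core of a free $F$-tree defines a \emph{one-edge free
splitting} $\sigma(e)$ of $F$. It is obtained from the core by collapsing all
edges outside the orbit of $e$. For a one-edge free splitting $\sigma$ let
$P_\sigma\subset\cK$ be the set of trees which have an edge $e$ with
$\sigma(e)=\sigma$. Each tree belongs to at most $3n-3$ of the sets $P_\sigma$.

\begin{lemma}\label{dichotomy}
There is a number $C_1$ such that for $\cB$ as in Lemma \ref{flow} and all
$T\in\cB$, $R\geq1$, $0\leq t\leq N$, one of the following holds.
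\begin{enumerate}
\item $d(T,\Phi_{t'}(T))\leq C_1R$ for all $t'\geq t$.
\item There is a splitting $\sigma$ such that $\Phi_t(T')\in P_\sigma$ for
every tree $T'$ which is joined to $T$ by a path in $\cB$ of length at most $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $R$ is an integer. The core of $\Gamma_t(T)$ is a union of
natural edges. Suppose first that the images of all these edges in $T$ are
$R$-collapsible. Marked by one orbit of natural vertices, the core is then an
$(R,3n+2)$-system. Its image in $\Gamma_{t'}(T)$ is a partial folding which
contains the core of $\Gamma_{t'}(T)$. Lemma \ref{partial} and Proposition
\ref{linear} give (1).

Otherwise there is a natural edge $\alpha_0$ in the core whose image is not
$R$-collapsible. Let $T=T_0,\dots,T_\ell$ be a path in $\cB$ with $\ell\leq R$.
We define arcs $\alpha_j\subset\Gamma_t(T_j)$ inductively, using part (2) of
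Lemma \ref{flow}. If $T_j$ collapses to $T_{j+1}$, let $\alpha_{j+1}$ be the
image of $\alpha_j$. If $T_{j+1}$ collapses to $T_j$, let $\alpha_{j+1}$ be the
smallest arc containing the edges which map onto edges of $\alpha_j$.

The images of the endpoints of the arcs $\alpha_j$ form two tracks. These
tracks cannot meet, so no $\alpha_j$ degenerates to a point. Moreover, no
$\alpha_j$ has a natural vertex in its interior. Indeed, this property passes
to the image under a collapse. It also passes to the lift, because the preimage
of an unmarked vertex of valence two is an arc of unmarked vertices of valence
two, possibly a single point; here we use that $\Gamma_t(T_{j+1})$ has no
unmarked leaves.

Consequently, all edges of $\alpha_j$ lie in the core and define the same
splitting. Consecutive arcs have an edge in common, so this splitting is the one
defined by $\alpha_0$. This proves (2).
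\end{proof}

\begin{theorem}\label{padded}
For every $n\geq2$, the groups $\Out(F_n)$ and $\Aut(F_n)$ are padded.
\end{theorem}
\begin{proof}
By Proposition \ref{extension} it suffices to treat $\Out(F_n)$, or equivalently
the graph $\cK$. Assume that the theorem holds in all ranks $k$ with $2\leq k<n$.

We first check that the sets $P_\sigma$ are padded with a common exponent. They
form finitely many orbits under $\Out(F_n)$, and the stabilizer of $\sigma$ acts
on $P_\sigma$ with finitely many orbits. The stabilizer of a free splitting is
undistorted in $\Out(F_n)$ \cite[Theorem 7]{HM13a}. So $P_\sigma$, with the metric
induced from $\cK$, is quasi-isometric to this stabilizer. Depending on whether
the splitting is an amalgam or an HNN extension, the stabilizer has a subgroup of
finite index isomorphic to
\[\Aut(F_k)\times\Aut(F_{n-k})\quad(1\leq k<n)\qquad\text{or}\qquad
F_{n-1}\rtimes\Aut(F_{n-1})\]
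(see \cite{HM13a}). The group $\Aut(F_1)$ is finite and $F_1\rtimes\Aut(F_1)$ is
virtually cyclic. Together with the induction hypothesis and Proposition
\ref{extension}, this shows that all these groups are padded.

It remains to verify part (2) of Lemma \ref{criterion} for the family of the sets
$P_\sigma$. Let $Y\subset\cK$ be finite of diameter at most $D$ and let
$1\leq R\leq D$. Choose a Cayley tree $o$ within distance one of a point of $Y$,
and apply Lemma \ref{flow} to the ball $\cB$ of radius $2D+1$ about $o$. This ball
contains all geodesics between points of $Y$. So by part (2) of that lemma, each
map $\Phi_t$ is $1$-Lipschitz on $Y$. The functions
\[\rho_y(t)=d(y,\Phi_t(y))\]
therefore satisfy the assumptions of Lemma \ref{times}, with a number $K$
depending only on $n$. We apply that lemma with $M=\max(K,C_1)R$.

Fix a splitting $\sigma_0$ with $o\in P_{\sigma_0}$. For $z\in Y-Y^*$ put
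$\lambda(z)=P_{\sigma_0}$. Such a point has distance at most $M+2KR$ from
$\Phi_0(z)$, and hence at most a uniform multiple of $R$ from $o$.

For $z\in Y^*$, part (2) of Lemma \ref{times} rules out the first alternative of
Lemma \ref{dichotomy} at time $t(z)$. Let $\sigma$ be a splitting as in the second
alternative and put $\lambda(z)=P_\sigma$. As $\Phi_{t(z)}(z)\in P_\sigma$, we have
$d(z,\lambda(z))\leq M+3KR$.

Now let $y\in Y$. For every $z\in Y^*\cap B(y,R)$, the set $\lambda(z)$ contains
the tree $\Phi_{t(z)}(y)$. By part (3) of Lemma \ref{times} there are at most
$2\log N+3$ such trees. Hence $\lambda$ takes at most
\[(3n-3)(2\log N+3)+1\]
values on $Y\cap B(y,R)$. This is bounded by a uniform multiple of $D$, and Lemma
\ref{criterion} shows that $\cK$ is padded.
\end{proof}

Theorems \ref{main} and \ref{partitions} follow from Theorem \ref{padded} and
Proposition \ref{embedding}.

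\end{document}
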